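# Stability conditions and special Lagrangians for projective K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the correspondence between special Lagrangians and stable objects predicted by Thomas–Yau and Joyce for projective K3 surfaces, in the following form. The holomorphic volume form determines a Bridgeland stability condition on the Fukaya category, for which the phases and the mass of a Lagrangian are bounded by its Lagrangian angle and its area. After an arbitrarily small deformation, every graded Lagrangian is an iterated extension of smooth special Lagrangians of non-increasing phase, and a stable one is isomorphic to a single special Lagrangian. This builds on the homological mirror symmetry theorem of Hacking–Keating [HK], and on work of Bridgeland [Br2] and Bayer–Macrì [BM1, BM2].

## 1. Introduction

### 1.1. Overview

A Calabi–Yau manifold carries a symplectic form $\omega$ and a holomorphic volume form $\Omega$. Its Fukaya category depends only on $\omega$. Conjectures of Thomas [Th], Thomas–Yau [TY] and Joyce [Jo] predict that $\Omega$ is recorded by a stability condition on this category, in the sense of Bridgeland [Br1], whose stable objects are the special Lagrangians. Solvability of the special Lagrangian equation would then be an algebraic question, as it is for the Hermitian Yang–Mills equation.

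Hacking and Keating identified the Fukaya category of a projective K3 surface with the derived category of a mirror K3 surface. The latter has many stability conditions, but the equivalence does not say how they relate to the Ricci-flat metric. This paper supplies the relation:

> *For every K3 surface with a Ricci-flat Kähler form of integral class, we construct the predicted stability condition. Up to an arbitrarily small deformation, a graded Lagrangian of any genus is isomorphic to a smooth special Lagrangian exactly when it is stable.*

Section 1.2 states the results, Section 1.3 compares them with earlier work, and Section 1.4 outlines the proof.

### 1.2. Formulation of the main results

Let $X$ be a K3 surface with a Ricci-flat Kähler form $\omega$ of integral class, and a holomorphic two-form $\Omega$ with $\Omega\wedge\bar\Omega=2\omega^2$. A *graded Lagrangian* is a closed connected embedded Lagrangian $L$ with a function $\theta_L\colon L\to\mathbb R$ such that $\Omega|_L=e^{i\pi\theta_L}\mathrm{vol}_L$. It is *special of phase $\phi$* if $\theta_L\equiv\phi$.

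A *brane* is a graded Lagrangian with a unitary rank one local system and the usual auxiliary data (§2.1). Let $\mathcal F(X)$ be the split-closed derived Fukaya category over the Novikov field $\Lambda$. Given a stability condition, we write $\phi^+(E)$ and $\phi^-(E)$ for the largest and smallest phases of the Harder–Narasimhan (HN) factors $A_j$ of $E$. The mass of $E$ is $m(E)=\sum|Z(A_j)|$.

**Theorem 1.1. The stability condition.** *There is a unique locally finite numerical stability condition $\sigma_\Omega$ on $\mathcal F(X)$ such that every brane $L$ satisfies $Z(L)=\int_L\Omega$ and*
$$\min\theta_L\le\phi^-(L)\le\phi^+(L)\le\max\theta_L.\tag{1.1}$$
*Moreover, $m(L)\le\mathrm{Area}(L)$ for every brane.*

**Theorem 1.2. Stable objects.** *The following hold for $\sigma_\Omega$.*

1. *A special Lagrangian brane is semistable. It is stable if its homology class is primitive, or if its local system is general.*
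2. *A homology class is the class of a stable object of phase $\phi$ if and only if it is represented by a smooth connected special Lagrangian of phase $\phi$.*
3. *The stable spherical objects are exactly the special Lagrangian spheres.*

For small $r\in H^1(L;\mathbb R)$, let $L_r$ denote a nearby Lagrangian with flux $r$.

**Theorem 1.3. Decomposition into special Lagrangians.** *Let $L$ be a graded Lagrangian of genus $g$. For all $r$ in a dense open subset of a neighbourhood of $0$, there are smooth connected special Lagrangians $K_1,\dots,K_m$, of phases $\phi_1\ge\dots\ge\phi_m$, with the following properties.*

1. *Every brane on $L_r$ has a filtration in $\mathcal F(X)$ whose factors are branes on $K_1,\dots,K_m$, in this order.*
2. *$\sum_j\mathrm{Area}(K_j)\le\mathrm{Area}(L_r)$.*
3. *The genera of the factors, counted once for each isomorphism class up to shift, add up to $g$.*

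**Corollary 1.4. The Thomas–Yau correspondence.** *For a graded Lagrangian $L$, the following are equivalent.*

1. *Some brane on $L$ is $\sigma_\Omega$-stable.*
2. *For a dense open set of small $r$, the branes on $L_r$ are isomorphic to branes on a smooth connected special Lagrangian $K_r$.*

*In this case $K_r$ is unique. In particular, a Lagrangian sphere is isomorphic to a special Lagrangian if and only if it is stable.*

These results do not cover all of Joyce's programme. We prove nothing about mean curvature flow, and our isomorphisms are in $\mathcal F(X)$ rather than Hamiltonian isotopies. We also do not enlarge the category so that every stable object is represented by a possibly singular special Lagrangian. One expects singular representatives at the fluxes omitted in Theorem 1.3.

### 1.3. Context on the Thomas–Yau–Joyce conjectures

*Non-compact cases.* Stability conditions of this kind were constructed for flat surfaces in [HKK], and for threefolds built from quadratic differentials in [BS]. Lotay–Oliveira [LO] proved a form of the Thomas–Yau conjecture for circle-invariant Lagrangians in Gibbons–Hawking spaces. Y. Li [Li] showed, under additional assumptions, that special Lagrangians in Stein Calabi–Yau manifolds satisfy a semistability condition.

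*General frameworks.* A general programme is developed in [HKKP]. Kapota–Solomon [KaS] construct a stability condition conditionally on conjectures about positive Lagrangians.

*K3 surfaces.* Hyperkähler rotation produces special Lagrangians in given homology classes; see for instance [LLS]. It does not say which objects of $\mathcal F(X)$ they are, and one class may contain infinitely many non-isomorphic Lagrangian spheres.

The closest earlier result is Stoppa's [St]. It concerns the sphere mirror to the structure sheaf near a large complex structure limit, and shows that stability for a suitable stability condition gives an isomorphic special Lagrangian. It is unconditional for certain quartics and sextic double planes and their mirrors, and leaves the converse open.

### 1.4. Overview of the proof

**(A)** *A Chern–Weil inequality.* Suppose the fibres of a special Lagrangian torus fibration are mirror to points. Family Floer theory [Fu, Ab] presents the mirror of a Lagrangian as a complex of normed bundles, whose curvature is $\mathrm{Im}\,\Omega$ on the sheets of the Lagrangian. We bound degrees of subsheaves by this curvature. This is a non-archimedean version of the Kobayashi–Lübke argument, suggested by the semi-flat dictionary of [LYZ].

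**(B)** *A starting point.* Using [HK], we find one $\Omega$ for which (A) applies, and prove (1.1) there for spheres.

**(C)** *Deforming $\Omega$.* An induction on area shows that, for general $\Omega$, if (1.1) holds for spheres up to a small error then it holds exactly. This gives a continuity method. Special Lagrangian tori are then stable, so (A) applies at a dense set of phases. The use of spherical objects to control a stability condition goes back to [Hu2].

**(D)** *A volume count.* Smooth special Lagrangians in a class $v$ sweep out part of the skeleton of the moduli space of stable objects, in the sense of [KoS, MN]. We show that this part accounts for the whole asymptotic volume of the moduli space, in the spirit of [BJ]. The fluxes of any other stable Lagrangian must therefore overlap it.

**Organisation of the paper.** Section 2 collects background. Step (A) is Section 3, steps (B) and (C) are Section 4, and step (D) is Section 5.

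## 2. Preliminaries

### 2.1. Conventions and Floer theory

Let $\Lambda$ be the Novikov field over $\mathbb C$ with real exponents, with $\operatorname{val}q=1$. It is abstractly isomorphic to $\mathbb C$, so algebraic results on complex K3 surfaces apply over it. A local system is *unitary* if its holonomy has valuation $0$. It is *general* if its reduction avoids a suitable proper subvariety of $H^1(L;\mathbb C^\times)$.

The auxiliary data of a brane are a spin structure and a tame almost complex structure $J$ with no non-constant holomorphic spheres or discs. See [Se, §8] and [SS, §2.5] for the resulting category. We use the sign conventions of [Jo]. The other convention gives the opposite category, which is harmless because $D^b(Y)$ is self-dual.

A *valued complex* $C$ has a finite basis $e_i$ with $\operatorname{val}\sum a_ie_i=\min(\operatorname{val}a_i+\operatorname{val}e_i)$, and a differential which does not lower valuations. Subquotients and determinants inherit valuations. Let $\beta(C)$ be the total amount by which the isomorphisms $d\colon\det(C^k/\ker d)\to\det(dC^k)$ raise valuations; this is the total length of the finite bars.

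An *$\varepsilon$-interleaving* is a homotopy equivalence whose maps lower valuations by at most $\varepsilon$, and whose homotopies lower them by at most $2\varepsilon$. It changes valuations on cohomology by at most $\varepsilon$. It changes $\beta$ by at most $2\varepsilon$ times the larger of the two dimensions [UZ, §8].

We use four standard properties of Floer theory [FOOO, Se, Fu, Ab].

**(F1) Degrees.** A transverse point $p\in L_0\cap L_1$ with characteristic angles $\pi\alpha_1,\pi\alpha_2\in(0,\pi)$ has degree
$$\alpha_1+\alpha_2+\theta_{L_0}(p)-\theta_{L_1}(p)$$
in $CF(L_0,L_1)$. We have $\chi(L_0,L_1)=-L_0\cdot L_1$, and $HF^*(L,L)=H^*(L;\Lambda)$ as rings. Composition followed by integration gives perfect, graded symmetric pairings.

**(F2) Action.** Floer complexes are valued complexes, with generators of valuation $0$. Moving one brane by a Hamiltonian with $|H|\le\varepsilon$ gives an $\varepsilon$-interleaving.

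**(F3) Change of $J$.** Given a brane $(L,\xi,J)$ and another choice $J'$, exactly one local system $\xi'$ admits a non-zero degree zero morphism $(L,\xi,J)\to(L,\xi',J')$. It has the same reduction as $\xi$. The morphism is an isomorphism, and can be scaled to induce $\varepsilon$-interleavings for all $\varepsilon>0$. (Perturb by a small perfect Morse function. To leading order the differential of the degree zero generator has components $\xi_i'/\xi_i-1$, so Hensel's lemma applies.)

**(F4) Families.** For a small box $P\subset H^1(L;\mathbb R)$, put $U_P=\operatorname{val}^{-1}(P)\subset H^1(L;\Lambda^\times)$. Weighting polygons by $z\in U_P$ gives a convergent family of modules over any given finite set of branes. By Fukaya's trick, its member at $z$ is a brane on $L_r$, where $r=\operatorname{val}z$, with local system $q^{-r}z$. Its derivative is the identification $H^1(L;\Lambda)=\mathrm{Ext}^1(L_r,L_r)$. We call this family a *chart*. After recentring at a rational Lagrangian, its coefficients are Puiseux series.

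Line bundles on $U_P$ are trivial. For $w\in\mathcal O(U_P)$, the valuation of $w(z)$ at a general $z$ over $r$ is a concave piecewise affine function of $r$. It is affine if $w$ is a unit.

### 2.2. Mirror symmetry

**Theorem 2.1** ([HK, Theorem 4.2 and Proposition 4.23]). *Let $Y_0$ be a type III K3 surface with split mixed Hodge structure and $2n$ triple points. Let $\mathcal Y$ be its semistable smoothing, over a disc with coordinate $t$, to which all line bundles lift. Let $(X,\omega)$ be the almost toric manifold with Lagrangian section over the dual complex of $Y_0$, so that $\int\omega^2=2n$. There is an embedding $\mathbb C((t))\subset\Lambda$ with $\operatorname{val}t=1$ such that the resulting projective K3 surface $Y$ over $\Lambda$ satisfies*
$$\mathcal F(X)\simeq D^b(Y).$$
*Line bundles correspond to Lagrangian sections.*

For the passage to $\Lambda$ see [HK, Remark 4.1]. The automatic generation argument used there applies equally when local systems are allowed. No new line bundles appear over $\Lambda$, because the monodromy is unipotent and $\mathrm{Br}\,\mathbb C((t))=0$.

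An object $E$ with $\dim\mathrm{Hom}^*(\mathcal L,E)=1$ for all line bundles $\mathcal L$ is a shifted point sheaf: by Serre vanishing, its cohomology sheaves have total Hilbert polynomial $1$. This applies to the smooth fibres.

Put $N=[\omega]^\perp\subset H_2(X;\mathbb Z)$. Sections and a fibre generate $N$, by the proof of [HK, Proposition 4.23]. Their mirrors generate the Mukai lattice of $Y$. Comparing Euler forms therefore identifies $N$ with the Mukai lattice. It has signature $(2,19)$, contains two orthogonal hyperbolic planes, and is spanned by its *roots*, the classes of square $-2$.

### 2.3. Background on stability conditions

Let $\mathrm{Spl}$ be the moduli space of simple objects of $D^b(Y)$ with no negative self-extensions. It is a smooth algebraic space with Mukai's symplectic form [In]. A chart defines an étale map $U_P\to\mathrm{Spl}$. We need the following facts.

**(S1)** The component $\mathrm{Stab}^\dagger(Y)$ covers a component of the set of $Z\in N\otimes\mathbb C$ whose real and imaginary parts span a positive plane orthogonal to no root. Only finitely many roots have $|Z|$ below a given bound [Br2].

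**(S2)** Let $H$ be a real ample class, and suppose that $Z=\exp(\beta+iH)$ sends no root of positive rank to $\mathbb R_{\le0}$. Then $Z$ is the central charge of some $\sigma\in\mathrm{Stab}^\dagger(Y)$ for which all points are stable of phase $1$.

Whenever all points of a possibly twisted K3 surface are stable of phase $1$, the heart $\mathcal P(0,1]$ is the tilt of coherent sheaves at the following torsion pair. The torsion class consists of sheaves whose non-zero torsion-free quotients have $\mathrm{Im}\,Z>0$. The torsion-free class consists of torsion-free sheaves whose subsheaves have $\mathrm{Im}\,Z\le0$. A stable object of phase $1$ is a point or the shift of a sheaf in the torsion-free class [Br2, §§10–11], [HMS, §3.1].

**(S3)** If $A_1,\dots,A_l$ are stable factors of $E$, pairwise non-isomorphic up to shift, then
$$\sum_i\dim\mathrm{Ext}^1(A_i,A_i)\le\dim\mathrm{Ext}^1(E,E).$$
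This is Mukai's lemma [HMS, §2], [BB, §2]. So stable factors of a sphere are spherical, and those of a torus have square $-2$ or $0$.

**(S4)** Stability is open in families. The stable objects of given class $v$ and phase, if there are any, form an irreducible space of dimension $v^2+2$. There are none if $v$ is isotropic and not primitive. There are none if $v^2>0$ and some isotropic $w$ has $v\cdot w=1$ and $Z(w)\in\mathbb RZ(v)$. For $v$ primitive isotropic and $\sigma$ generic, the moduli space is a K3 surface $Y'$, and the universal family gives $D^b(Y)\simeq D^b(Y',\alpha)$. See [To], [BM1, §§6–7] and [BM2, Theorems 2.15 and 5.7].

A *top factor* of $E$ is a stable subobject of its first HN factor. A *bottom factor* is a stable quotient of its last HN factor. The former maps non-trivially to $E$, and $E$ maps non-trivially to the latter.

**Lemma 2.2.** *Let $A$ be a top factor of $E$, of phase $\psi$. If $K$ is semistable with phase in $(\psi-1,\psi)$ and $K\cdot A<0$, then $\mathrm{Hom}(K,E)\ne0$. The dual statement holds for bottom factors.*

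*Proof.* Phases and Serre duality give $\mathrm{Ext}^i(K,A)=0$ for $i\ne0,1$. As $\chi(K,A)>0$, we get $\mathrm{Hom}(K,A)\neq0$. The cone of $A\to E$ has phases at most $\psi$, so $\mathrm{Hom}(K,A)$ injects into $\mathrm{Hom}(K,E)$. ∎

### 2.4. Hyperkähler rotation

We fix $\omega$ and let $\Omega$ vary among forms making $(\omega,\mathrm{Re}\,\Omega,\mathrm{Im}\,\Omega)$ a hyperkähler triple. The periods vary in a component $\mathcal D$ of the set of $Z\in N\otimes\mathbb C$ with $Z^2=0$ and $Z\cdot\bar Z=2\omega^2$ which are orthogonal to no root. By the Torelli theorems, Yau's theorem and Moser's argument, paths and small neighbourhoods in $\mathcal D$ lift to smooth families of such forms.

Write $e^{-i\pi\theta}\Omega=x_\theta+iy_\theta$. There is a complex structure $J_\theta$ with Kähler form $x_\theta$ and holomorphic form $\omega-iy_\theta$. Its smooth curves are the special Lagrangians of phase $\theta$, and
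$$\mathrm{Pic}(X,J_\theta)=\{v\in N: y_\theta\cdot v=0\}.$$

An elliptic fibration is *nodal* if each singular fibre is irreducible with one node. Call $\Omega$ *general* if:

- (a) $Z(v)$ and $Z(v')$ are proportional over $\mathbb R$ only when $v,v'\in N$ are proportional;
- (b) every primitive isotropic class in $N$ is the fibre class of a nodal elliptic fibration for some $J_\theta$.

Under (a), Riemann–Roch shows that each root $\delta$ is represented by a special Lagrangian sphere $K_\delta$.

**Lemma 2.3.** *Almost every point of $\mathcal D$ is general.*

*Proof.* This is clear for (a). Given (a), a primitive isotropic class $a$ generates the Picard group of some $J_\theta$, so it is the fibre class of an elliptic fibration. In the $19$-dimensional deformation space of this fibration, the non-nodal ones form a proper analytic subset [FM, Chapter I]. The periods $\omega-iy$, with $y$ real and orthogonal to $\omega$ and $a$, form a totally real submanifold of real dimension $19$. It meets a proper analytic subset in a null set. Finally, $\Omega\mapsto y_\theta$ is a submersion to this submanifold, and there are countably many $a$. ∎

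The next lemma is the index argument of [TY].

**Lemma 2.4.** *We have $\mathrm{Hom}(L_0,L_1)=0$ if $\min\theta_{L_0}>\max\theta_{L_1}$, and also if $L_0,L_1$ are distinct special Lagrangians of the same phase.*

*Proof.* In the first case, after a small perturbation all intersection points have positive degree by (F1). In the second, $L_0$ and $L_1$ are distinct irreducible curves. A small Hamiltonian isotopy, holomorphic near their intersection points, makes them transverse. All degrees are then integers in $(0,2)$. ∎

## 3. A Chern–Weil inequality for special Lagrangian fibrations

Throughout this section $y=\mathrm{Im}\,\Omega$, and $f\colon X\to B=\mathbb P^1$ is a nodal $J_0$-holomorphic elliptic fibration. We grade the smooth fibres $F_b$ with phase $1$.

We assume given an equivalence $\mathcal F(X)\simeq D^b(Y',\alpha)$ with a twisted K3 surface, under which *every brane on a smooth fibre is a point*. Sheaves are $\alpha$-twisted, and $y(\mathcal G)$ is the pairing of $y$ with the class of $\mathcal G$. The integral affine functions on $B$ defined by $\omega$ are real parts of periods of $\omega-iy$, so they are harmonic.

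### 3.1. The family Floer complex

Let $P\subset B$ be a small box of regular values over which a brane $L$ is transverse to the fibres. For each sheet $S$ of $L$ over $P$, let $y_S$ be the form $y|_S$ regarded as a two-form on $P$. We normalise $dd^c$ to be the Laplacian in a conformal coordinate.

**Lemma 3.1.** *There are an étale map $\iota\colon U_P\to Y'$ and a complex $C$ of free $\mathcal O(U_P)$-modules, with basis $e_S$ indexed by the sheets, such that:*

1. *$C\simeq\iota^*L\otimes\mathcal N$, for a twisted line bundle $\mathcal N$ independent of $L$.*
2. *If $e_S$ has degree $k$, then $|\theta_L+k|<1$ on $S$, and $y_S$ has the sign of $\sin\pi(\theta_L+k)$.*
3. *There are smooth functions $h_S$ with $dd^ch_S=y_S$ such that, for $z$ over $b$, the rule $\operatorname{val}e_S=h_S(b)$ gives the valuation of $CF(F_b,L)[2]$, up to a constant independent of $L$.*

*Proof.* Apply (F4) to a fibre, and let $C$ be the value of the resulting module on $L$, shifted by $2$. The chart is a family of points, hence a line bundle on the graph of a map $\iota$. This gives (1).

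By (F1), $k+2=\alpha_1+\alpha_2+1-\theta_L$, and $f|_S$ preserves orientation exactly when $k$ is even. Since $y|_L=\sin(\pi\theta_L)\mathrm{vol}_L$, this gives (2).

For (3), fix a holomorphic section $S_0$ over $P$. Each sheet is the fibrewise translate of $S_0$ by the differential of a function. In Fukaya's trick, the area of a strip varies by the difference of two such functions plus an affine term, and the affine term is recorded by $z$. So these functions give the valuations $h_S$, up to a universal sign. In coordinates with $\omega-iy=dw\wedge d\zeta$ and $S_0=\{w=0\}$, the sheet is $w=\pm2\,\partial h_S/\partial\zeta$. Hence $y_S=\pm dd^ch_S$.

To find the sign, let $S_1$ be a section near $S_0$, meeting it over $b_0$ in a transverse point $p$ of degree $0$ in $CF(S_0,S_1)$. By (F1), $S_1$ has small positive phase at $p$, so $y_{S_1}>0$. Composition with $p$ is given by a small triangle, whose area is $h_{S_1}-h_{S_0}$ plus an affine function. This area has a non-degenerate minimum at $b_0$. So the sign is positive. ∎

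### 3.2. The inequality

After a $C^1$-small Hamiltonian perturbation, we may assume that the finitely many Lagrangians under discussion are in general position [AGV]. They then avoid the nodes, are transverse to the singular fibres, and project to $B$ with only folds and cusps. Apart from finitely many points, their critical values form smooth arcs, each the image of a single fold.

Let $\mathcal H^k$ be the cohomology sheaves of $L$. For a subsheaf $\mathcal K\subset\mathcal H^k$, let $\tilde{\mathcal K}\subset C^k$ be its preimage among the cocycles. We consider five kinds of determinant line $\lambda$ on $Y'$, each with a description on charts and a two-form $\nu$ on $B$.

- **(a)** $\lambda=\det L$, which on charts is $\bigotimes(\det C^k)^{(-1)^k}$. Put $\nu=\sum(-1)^{\deg S}y_S$.
- **(b)** Given exact sequences $0\to\mathcal K_k\to\mathcal H^k\to\mathcal Q_k\to0$, take $\lambda=\bigotimes\det\mathcal K_k\otimes(\det\mathcal Q_k)^{-1}$. On charts this is $\bigotimes(\det\tilde{\mathcal K}_k)^2\otimes(\det C^k)^{-1}$, since the coboundaries cancel. Put $\nu=\sum|y_S|$.
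- **(c)** Suppose $\theta_L>0$, so that $C^k=0$ for $k>0$. For $\mathcal Q=\mathcal H^0/\mathcal K$ of positive rank, take $\lambda=(\det\mathcal Q)^{-1}$. On charts this is $\det\tilde{\mathcal K}\otimes(\det C^0)^{-1}$. Put $\nu=-\min_{\deg S=0}y_S<0$.
- **(d)** Suppose $\theta_L<1$, so that $C^k=0$ for $k<-1$. For $\mathcal K\subset\mathcal H^{-1}$ of positive rank, take $\lambda=\det\mathcal K$. On charts this is $\det\tilde{\mathcal K}$. Put $\nu=\max_{\deg S=-1}y_S<0$.
- **(e)** For $\mathcal G$ of rank one on a curve $D$, take $\lambda=(\det\mathcal G)^{-1}=\mathcal O(-D)\subset\mathcal O$, and put $\nu=0$. If $D$ misses all the charts, we also allow $\lambda=\det\mathcal G$.

The signs in (c) and (d) follow from Lemma 3.1(2). For $\lambda=\bigotimes(\det\mathcal G_j)^{n_j}$, put $v(\lambda)=\sum n_j[\mathcal G_j]\in N$.

At a general $z$, the description on charts gives $\lambda$ a valuation. In (c) and (d) it is induced from the cohomology of $C_z$. In (a) and (b) it is the valuation induced from cohomology, corrected by sums of bar lengths with signs. So in all cases an $\varepsilon$-interleaving changes it by $O(\varepsilon)$, provided the number of sheets is bounded.

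**Proposition 3.2.** *In each case, $y\cdot v(\lambda)\le\int_B\nu$.*

*Proof.* <u>Step 1:</u> the local inequality. Let $V\subset C^k$ be a submodule of rank $\rho$. A generator of $\det V$ maps to $\sum_{|I|=\rho}w_Ie_I\in\bigwedge^\rho C^k$, with $w_I\in\mathcal O(U_P)$. Its valuation at a general point over $b$ is
$$\min_I\Big(\operatorname{val}w_I(b)+\sum_{S\in I}h_S(b)\Big).\tag{3.1}$$
Each $\operatorname{val}w_I$ is concave, hence superharmonic. So $dd^c$ of (3.1) is at most $\max_I\sum_{S\in I}y_S$.

It follows in each case that the valuation of a local generator of $\lambda$ has $dd^c\le\nu$. In case (a) equality holds, and $\int_B\nu=y(L)$.

<u>Step 2:</u> reduction to a function. Write $v(\lambda)=\sum a_i[L_i]$ for some branes $L_i$, and let $\nu_i$ be the form of type (a) for $L_i$. The line bundle $\lambda\otimes\bigotimes(\det L_i)^{-a_i}$ is untwisted and numerically trivial, so it has a nowhere vanishing section.

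Let $u(b)$ be the valuation of this section at a general point over $b$. The total rank is zero, so $\mathcal N$ and the constants in Lemma 3.1(3) cancel. By (F3), $u$ is independent of the chart. It is therefore a continuous function away from the critical values, where it satisfies
$$dd^cu\le\mu:=\nu-\sum a_i\nu_i.\tag{3.2}$$
It suffices to extend (3.2) over all of $B$, since integrating it gives the proposition. Let $\kappa=\sum|y_S|$, summed over the sheets of all our Lagrangians. This is integrable, and $|\mu|$ is bounded by a multiple of it.

<u>Step 3:</u> folds. Near a fold there are fibred Darboux coordinates in which the Lagrangian is $\{b_1=p_1^2,\ p_2=0\}$. Choose a compactly supported function $\chi$ with $s^2+\chi'(s)\ge1$ for all $s$. The Hamiltonian $\delta^{3/2}\chi(p_1/\sqrt\delta)$, cut off outside a fixed neighbourhood, moves this piece to
$$\{b_1=p_1^2+\delta\chi'(p_1/\sqrt\delta),\ p_2=0\}\subset\{b_1\ge\delta\}.$$
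Over the strip $|b_1|<\delta$, the two folding sheets have disappeared and the others are unchanged.

Let $u^\delta$ be the function defined by the perturbed Lagrangian. On the strip, $dd^cu^\delta\le\mathrm{const}\cdot\kappa$ by Step 1, and $|u-u^\delta|=O(\delta^{3/2})$ by (F2).

Let $\varphi\ge0$ be a test function with small support. Let $\chi_\delta$ be a cut-off function of $b_1/\delta$, supported in the strip and equal to $1$ near the arc. Then
$$\langle dd^cu,\varphi\rangle\le\int(1-\chi_\delta)\varphi\,\mu+\mathrm{const}\int\chi_\delta\varphi\,\kappa+\int(u-u^\delta)\,dd^c(\chi_\delta\varphi).$$
The last term is $O(\delta^{3/2}\cdot\delta^{-1})$. Letting $\delta\to0$ extends (3.2) across the arcs.

<u>Step 4:</u> $u$ is bounded below near the remaining finitely many points. If the fibre is smooth, perturb the Lagrangians to be transverse to it. The perturbed function is continuous, and differs from $u$ by a bounded amount.

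Now consider a nodal fibre. Choose a coordinate $\zeta=s+i\tau$ on $B$, centred at the singular value, for which the periods are $d\zeta$ and $\big(\frac{\log\zeta}{2\pi i}+\text{holomorphic}\big)d\zeta$. Then $s$ is an affine function. The segments $\{s=\mathrm{const}\neq0,\ |\tau|\le\epsilon\}$ are straight, with affine parameter $\ell$ given by
$$d\ell=W\,d\tau,\qquad W=-\tfrac1{2\pi}\log|\zeta|+\text{smooth}.$$
Their lengths are bounded, and so is the total variation of $1/W$ along them.

All sheets are Lagrangian sections over the whole disc. As the fibre is irreducible, they are translates of one holomorphic section by functions $h_S$ which are smooth on the disc. So $dh_S/d\ell=W^{-1}\partial_\tau h_S$ has uniformly bounded total variation along the segments.

By (3.1), $u$ is therefore a concave function plus a uniformly bounded function on each segment. The endpoints lie in a compact set on which $u$ is continuous. Hence $u$ is bounded below.

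<u>Step 5:</u> conclusion. Near one of these points, let $\psi$ be a logarithmic potential of the positive part of $\mu$. It is bounded above. Then $u-\psi$ is superharmonic and bounded below on a punctured disc, so it extends superharmonically. Thus $dd^cu$ has no positive atom there, and (3.2) holds on $B$. ∎

### 3.3. Consequences for stability

Pairing $y$ with sheaves supported on curves defines a class $H\in\mathrm{NS}(Y')_{\mathbb R}$, with $H^2=y^2>0$.

**Corollary 3.3.** *The class $H$ is ample, and every curve in $Y'$ meets a chart.*

*Proof.* By case (e), $H$ is nef, and $H\cdot D=0$ if $D$ misses the charts. An irreducible curve with $H\cdot D=0$ is a $(-2)$-curve. It would give a root orthogonal to $y$ and to the fibre, and hence a $J_0$-holomorphic $(-2)$-curve in a fibre of $f$. The fibres are irreducible, so there is no such curve. ∎

**Corollary 3.4.** *Let $\sigma$ be a stability condition with central charge $\int\Omega$ for which all points of $Y'$ are stable of phase $1$. Let $L$ be a brane, with HN factors $A_j$.*

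1. *If $\theta_L>0$, then $\phi^-(L)>0$ or a shifted point is a bottom factor of $L$.*
2. *If $\theta_L<1$, then $\phi^+(L)<1$ or a shifted point is a top factor of $L$.*
3. *$\sum_j|\mathrm{Im}\,Z(A_j)|\le\int_L|\mathrm{Im}\,\Omega|$.*

*Proof.* We may put $L$ in general position. We use (S2) throughout. By Corollary 3.3, a sheaf which vanishes on all charts has finite support.

(1) The truncation $\tau_{\ge1}L$ has finite support, so its stable factors are shifted points of phase at most $0$. By case (c), $\mathcal H^0$ lies in the torsion class. Hence $\tau_{\le0}L$ has positive phases.

(2) The sheaves $\mathcal H^k$ for $k\le-2$, and the torsion of $\mathcal H^{-1}$, have finite support. They form an object $L'\to L$ whose stable factors are shifted points of phase at least $2$. By case (d), the cone has phases at most $1$. So we are done unless $L'=0$ and $L$ has a top factor $\mathcal G[1]$, with $\mathcal G$ in the torsion-free class and $y(\mathcal G)=0$. The image of $\mathcal G\to\mathcal H^{-1}$ would then be non-zero with $y\ge0$, contradicting (d).

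(3) Apply case (b), with $\mathcal K_k$ and $\mathcal Q_k$ the parts of $\mathcal H^k$ in the torsion and torsion-free classes. The left-hand side equals $\sum_k\big(y(\mathcal K_k)-y(\mathcal Q_k)\big)$. ∎

## 4. Construction of the stability condition

Multiplying $\omega$ and $\Omega$ by a positive integer changes $\mathcal F(X)$ only by an automorphism of $\Lambda$. It does not affect our theorems, so we do so freely.

### 4.1. A starting point

**Lemma 4.1.** *Let $f\colon X\to B$ be a nodal $J_0$-holomorphic elliptic fibration with a holomorphic section $L_0$. After rescaling, there is an equivalence $\mathcal F(X)\simeq D^b(Y)$, with $Y$ as in Theorem 2.1, under which every brane on a smooth fibre is a point.*

*Proof.* The map $f$ is an almost toric fibration for $\omega$, and $L_0$ is a Lagrangian section. Holonomies of a prequantum connection give affine coordinates on $B$ with transition maps in $SL_2(\mathbb Z)\ltimes\mathbb Z^2$. Each node lies on an integral invariant line, because its vanishing cycle bounds a Lagrangian disc along that line.

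Slide each node to a rational point, inside disjoint small discs $D_i$. After rescaling, the new base has a triangulation by unimodular triangles, with the nodes as vertices and their invariant directions along edges. This is the dual complex of a type III K3 surface $Y_0$, as in [AET]. Ordinary vertices give toric components, and nodes give toric surfaces blown up at one boundary point. We choose $Y_0$ to have split mixed Hodge structure. By [HK, §3.2.1], the fibration in Theorem 2.1 differs from $f$ only by nodal slides and changes of local model over the $D_i$.

Over $D_i$, any Lagrangian section is the translate of $L_0$ by an exact one-form. So, after a Hamiltonian isotopy, it agrees with $L_0$ over all the $D_i$. Such a section persists during the modifications. Moser's argument turns it into an isotopy of Lagrangian spheres, which is Hamiltonian. Hence every line bundle on $Y$ is mirror to a section of $f$ itself.

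By §2.2, each fibre brane is a shifted point. The shift is constant on charts, and hence constant, so we may normalise it to be zero. ∎

**Remark 4.2.** In [HK] the equivalence is built for one $Y_0$ with given invariants, and carried to the others by elementary modifications. These act on $X$ by nodal slides. The argument just given shows that the assertion about sections in Theorem 2.1 is preserved by this process.

**Proposition 4.3.** *There are a deformation $\Omega_0$ of $\Omega$, and a stability condition $\sigma_0\in\mathrm{Stab}^\dagger(Y)$ with central charge $\int\Omega_0$, such that every Lagrangian sphere satisfies (1.1).*

*Proof.* <u>Step 1:</u> choice of $\Omega_0$. Fix a hyperbolic plane $U\subset N$. Outside a proper closed analytic subset, periods orthogonal to $U$ give K3 surfaces with a nodal elliptic fibration and a section. As in Lemma 2.3, we can choose such a period $\omega-iy$, with $y$ a multiple of a rational class.

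Choose a very general $x\in y^\perp$ with $x+iy\in\mathcal D$, and let $\Omega_0$ have this period. Then $y$ takes discrete values on $N$. Moreover, condition (a) of §2.4 holds whenever $y\cdot v\ne0$. Indeed, if $Z(v')$ is proportional to $Z(v)$, then $x$ is orthogonal to $(y\cdot v)v'-(y\cdot v')v$, which is a multiple of a rational vector in $y^\perp$ and so must vanish.

<u>Step 2:</u> choice of $\sigma_0$. Apply Lemma 4.1 to the fibration. The central charge is a positive multiple of $\exp(\beta+iH)$, and $H$ is ample by Corollary 3.3. A root $\delta$ of positive rank with $y\cdot\delta=0$ lies in $\mathrm{Pic}(X,J_0)$ and has positive degree on the fibres. It is therefore effective, so $Z(\delta)>0$. Now (S2) provides $\sigma_0$.

<u>Step 3:</u> special spheres. Each root with $y\cdot\delta>0$ is represented by a special Lagrangian sphere $K_\delta$ of phase $\phi\in(0,1)$. We show by induction on $y\cdot\delta$ that it is stable of phase $\phi$.

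By (S3) and Corollary 3.4, its HN phases lie in $(0,1)$. If it is not stable then it is not semistable, by (a). It then has a spherical top factor $A$ of phase $\psi>\phi$, with $0<y(A)<y\cdot\delta$. By induction $K_{[A]}$ is stable of phase $\psi$. Since $\chi(K_{[A]},A)=2$, it is isomorphic to $A$. This contradicts Lemma 2.4.

So every stable spherical object of non-integer phase is a special Lagrangian sphere of that phase.

<u>Step 4:</u> arbitrary spheres. Suppose a sphere $L$ has a top factor of phase $\psi>\max\theta_L$. This factor is spherical. If $\psi\notin\mathbb Z$, Step 3 and Lemma 2.4 give a contradiction. If $\psi\in\mathbb Z$, shift so that $\psi=1$ and apply Corollary 3.4(2). Bottom factors are treated in the same way. ∎

### 4.2. Deformation argument

Choose a path $\Omega_s$ from $\Omega_0$ to $\Omega_1=\Omega$ which is general for almost all $s$. This is possible by Lemma 2.3 and Fubini's theorem. By (S1) it lifts to a path $\sigma_s$ starting at $\sigma_0$.

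The angles $\theta_L$ vary continuously with $s$, uniformly in $L$, because the Lagrangian Grassmannian bundle of $X$ is compact. The same holds for $\phi^\pm(L)$, by the definition of the topology on the stability space.

**Proposition 4.4.** *For all $s$, every Lagrangian sphere satisfies (1.1). For general $\Omega_s$, the $\sigma_s$-stable spherical objects are the special Lagrangian spheres.*

*Proof.* The set of $s$ for which the first assertion holds is closed and contains $0$. Near a point of this set, (1.1) holds for spheres with an error less than $1/4$. It suffices to prove both assertions for general $\Omega_s$ under this weaker hypothesis, since such $s$ are dense.

Suppose some special Lagrangian sphere is not stable of its own phase. By (S1) there is such a sphere $K$ with $|Z(K)|$ minimal. Let $\phi$ be its phase. By (a), $K$ is not semistable, so it has a spherical top factor $A$ of phase $\psi>\phi$.

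The central charges of the stable factors of $K$ lie in a sector of angle less than $\pi/2$, and there are at least two of them. Hence $|Z(A)|<|Z(K)|$. By minimality $K_{[A]}$, graded with phase $\psi$, is stable, and so isomorphic to $A$. This contradicts Lemma 2.4, and proves the second assertion.

The top and bottom factors of any sphere are now special Lagrangian spheres. Lemma 2.4 then gives (1.1). ∎

**Lemma 4.5.** *For general $\Omega_s$, every brane on a special Lagrangian torus is $\sigma_s$-stable of the same phase.*

*Proof.* Let $T$ be such a brane, of phase $\phi$. Suppose it has a top factor $A$ of phase $\psi>\phi$. By Proposition 4.4 and Lemma 2.4, $A$ is not spherical. So $a=[A]$ is isotropic, by (S3).

Choose a root $\delta$ with $\delta\cdot a<0$, and a class $D\in a^\perp$ with $D^2>0$. For $j\in\mathbb Z$, the class
$$\delta_j=\delta+j(\delta\cdot a)D-\Big(j\,\delta\cdot D+\tfrac12j^2D^2(\delta\cdot a)\Big)a$$
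is a root with $\delta_j\cdot a<0$. By (a), $Z(D)/Z(a)$ is not real. So as $j\to\pm\infty$, the phase of $\delta_j$ tends to that of $a$ from opposite sides.

We thus find a stable special Lagrangian sphere $K$, with phase in $(\max(\phi,\psi-1),\psi)$ and $K\cdot A<0$. Lemmas 2.2 and 2.4 now contradict each other. The same argument applies to bottom factors, so $T$ is semistable of phase $\phi$. The class of a smooth elliptic curve is primitive, so $T$ is stable by (a). ∎

### 4.3. Proof of Theorem 1.1

*Existence.* By continuity it suffices to prove the inequalities for general $\Omega_s$. Rational directions are dense in the isotropic cone of $N_{\mathbb R}$, so the phases of isotropic classes form a dense set $\Theta\subset\mathbb R$.

Let $\theta\in\Theta$. By condition (b), Lemma 4.5 and (S4), the form $e^{-i\pi\theta}\Omega_s$ satisfies the hypotheses of Section 3. Corollary 3.4 applies to the correspondingly rotated stability condition.

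Given a brane $L$, choose $\theta\in\Theta$ just below $\min\theta_L$, and not congruent modulo $\mathbb Z$ to an HN phase of $L$. The second alternative in Corollary 3.4(1) is then excluded, so $\phi^-(L)>\theta$. The upper bound follows in the same way. This proves (1.1).

Corollary 3.4(3) gives
$$\sum_j\big|\mathrm{Im}(e^{-i\pi\theta}Z(A_j))\big|\le\int_L\big|\mathrm{Im}(e^{-i\pi\theta}\Omega_s)\big|$$
for $\theta\in\Theta$, and hence for all $\theta$. Integrating over $\theta\in[0,1]$ gives $m(L)\le\int_L|\Omega_s|=\mathrm{Area}(L)$. We put $\sigma_\Omega=\sigma_1$.

*Uniqueness.* Let $\sigma'$ be another stability condition as in the theorem, and let $E$ be $\sigma'$-semistable of phase $\phi$. Let $A$ be a top factor of $E$ for $\sigma_\Omega$, of phase $\psi$.

Choose $w\in N$ with direction close to that of $x_{\psi-3/4}$. Then $w^2>0$ and $w\cdot A<0$, and $w$ is effective for some $J_\theta$ with $\theta$ close to $\psi-3/4$. Some irreducible component pairs negatively with $A$. Every irreducible curve on a K3 surface is linearly equivalent to a smooth connected one [Hu1, Chapter 2]. So there is a special Lagrangian $K$ of phase $\theta$ with $K\cdot A<0$.

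Now $K$ is semistable for both stability conditions, and $\mathrm{Hom}(K,E)\neq0$ by Lemma 2.2. Hence $\theta\le\phi$, and so $\psi\le\phi+3/4$. Together with the dual bound, this puts the two slicings at distance less than $1$. They agree by [Br1, Lemma 6.4]. ∎

By uniqueness and the construction, $\sigma_\Omega$ depends continuously on $\Omega$.

### 4.4. Stable objects

**Lemma 4.6.** *The stable factors of a special Lagrangian brane $L$ have classes proportional to $[L]$. In particular, $L$ is stable if $[L]$ is primitive.*

*Proof.* The linearisation of $\theta_L$ under Hamiltonian deformations is the Laplacian. By the implicit function theorem, for each $\Omega'$ near $\Omega$ there is a Hamiltonian isotopic special Lagrangian. So $L$ is semistable for all nearby $\sigma_{\Omega'}$, and their $GL_2^+(\mathbb R)$-translates fill a neighbourhood of $\sigma_\Omega$.

A stable subobject of non-proportional class would destabilise $L$ somewhere in this neighbourhood. So every stable subobject has proportional class. Pass to the quotient and repeat. ∎

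**Proposition 4.7.** *Let $A$ be stable of phase $\phi$ and class $v$. If $v^2=-2$, then $A$ is a special Lagrangian sphere. Otherwise the linear system $|v|$ on $(X,J_\phi)$ is base point free, and its general member is smooth and connected.*

*Proof.* The class $v$ lies in $\mathrm{Pic}(X,J_\phi)$, and is effective by Riemann–Roch. Each $(-2)$-curve $S$ is stable of phase $\phi$, by Lemma 4.6. So either $A\cong S$, or $v\cdot S=\dim\mathrm{Ext}^1(S,A)\ge0$. If $A$ is not such a curve, then $v$ is nef and $v^2\ge0$.

If $v^2=0$, then $v$ is primitive by (S4), and $|v|$ is an elliptic pencil. If $v^2>0$, Saint-Donat's theorem [Hu1, Chapter 2] gives the claim unless an elliptic curve has degree $1$ on $v$. That case is excluded by (S4). ∎

This proves Theorem 1.2, except for stability with a general local system, which also gives the "if" part of (2). We prove it in Corollary 5.3.

## 5. Existence of special Lagrangian representatives

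### 5.1. The symplectic form and generic filtrations

Let $k\subset\Lambda$ be the field of convergent Puiseux series in $t$, and let $\hat k$ be its completion. The surface $Y$ and the components of $\mathrm{Spl}$ are defined over $k$. We centre charts at rational Lagrangians, so that they are defined over $\hat k$.

Call a flux $r$ *irrational* if $1$ and its coordinates are linearly independent over $\mathbb Q$. The Berkovich space of $U_P$ over $\hat k$ then has a single point above $r$. Its residue field is $\mathbb C$, and the sets $U_{P'}$ with $P'\ni r$ form a basis of its neighbourhoods.

Let $\eta$ generate the relative dualising sheaf of $\mathcal Y$, with residue $\pm1$ at the triple points. It determines Mukai's form $\eta_M$ on $\mathrm{Spl}$, normalised to equal $\eta$ on the component of points. On a component of dimension $2g$, put $\mathrm{vol}=\eta_M^g/g!$. We abbreviate $d\log z=\bigwedge_i d\log z_i$.

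**Lemma 5.1.** *There is $c\in\hat k$, of valuation $0$ and with leading coefficient a non-zero integer, such that $\mathrm{vol}=\pm c^g\,d\log z$ on every chart of genus $g$.*

*Proof.* Mukai's form is composition followed by the Serre trace. On a brane $L$ this trace is $c_L\int_L$ for some constant $c_L\ne0$. Both traces give perfect graded symmetric pairings, so $c_K=\pm c_L$ whenever $\mathrm{Hom}^*(K,L)\ne0$. Comparing with line bundles shows that $c_L=\pm c$ for a single constant $c$. By (F4), $\eta_M$ is $\pm c$ times the cup product form. This gives the formula.

To compute $c$, use a chart $U_P\to Y$ of fibres from Lemma 4.1. After shrinking $P$ around an irrational point, all of $U_P$ specialises to one closed point of $Y_0$. If that point is not a triple point, then $\eta$ is exact on its residue domain. This is impossible, because an exact form on $U_P$ has no constant multiple of $d\log z$ in its expansion.

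At a triple point $t_0t_1t_2=t$, we have
$$\eta=(\pm1+O(t))\,d\log t_1\wedge d\log t_2+\text{exact}.$$
The $t_i$ are units on $U_P$, with leading monomials $z^{m_i}$ say. Comparing constant terms gives $c=\pm\det(m_1,m_2)(1+O(t))$. ∎

**Lemma 5.2.** *Let $M$ be a component of $\mathrm{Spl}$ of dimension $2g$. There are a $k$-variety $T$, étale over $M$, and a filtration of the family over $T$ whose factors are generically stable of non-increasing phase.*

*Let $A_1,\dots,A_l$ be the generically distinct factors up to shift, lying in components $M_i$ of dimension $2g_i$. Then $\sum g_i=g$, and $T\to\prod M_i$ is étale. It pulls the product volume form back to a non-zero rational multiple of $\mathrm{vol}$.*

*Proof.* Each $\Lambda$-point of $M$ has such a filtration. Filtered objects with factors in $\mathrm{Spl}$ are parametrised by countably many $k$-varieties, and stability is open. As $\Lambda$ is uncountable, one of these varieties has generically stable factors of non-increasing phase and dominates $M$. A general locally closed subvariety of dimension $2g$ gives $T$.

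Traces are additive for filtered complexes. So on $T$ we have $\eta_M=\sum n_i\,\eta_{M_i}$, where $n_i$ is the signed multiplicity of $A_i$. Since $\eta_M$ is non-degenerate, $T\to\prod M_i$ is an immersion, and $g\le\sum g_i$. The opposite inequality is (S3). So the map is étale, and taking top powers gives the last claim. ∎

**Corollary 5.3.** *A special Lagrangian with a general local system is stable.*

*Proof.* By Lemma 4.6 we may assume that the class is $mv_0$, with $v_0^2\ge2$. A general unitary point of the chart lies in the image of any given dense open subset of $T$. Its distinct stable factors have classes $k_iv_0$, by Lemma 4.6, and multiplicities $n_i\ge1$. Lemma 5.2 gives
$$\sum_{i=1}^l(k_i^2v_0^2+2)=\Big(\sum_i n_ik_i\Big)^2v_0^2+2.$$
The right side exceeds the left by at least $2(l-1)^2$. So $l=1$, and then $n_1=1$. ∎

This completes the proof of Theorem 1.2.

### 5.2. Two volumes

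Let $v$ be the class of a stable object of phase $\phi$, with $v^2=2g-2$. Let $M(v)$ be the component of $\mathrm{Spl}$ containing these stable objects; it is well defined by (S4).

Let $B(v)\subset|v|=\mathbb P^g$ be the locus of smooth curves. Flux gives it an integral affine structure, and hence a Lebesgue measure. By Corollary 5.3, the charts around points of $B(v)$ map to $M(v)$. By Lemma 2.4 and (F3), these charts are injective, and branes over different points of $B(v)$ are not isomorphic.

**Lemma 5.4.** *The volume of $B(v)$ is $n^g/g!$, where $2n=\int_X\omega^2$.*

*Proof.* We may assume $g\ge1$. The Lebesgue measure is $|\varpi^g|/g!$, where $\varpi$ is the cup product form on $T_CB(v)=H^1(C;\mathbb R)$. On normal fields $\xi,\xi'$ its value is $\int_C\iota_\xi\omega\wedge\iota_{\xi'}\omega$. So, up to sign, $\varpi$ is the fibre integral of $\omega^2/2$ over the universal curve.

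Equivalently, $\pm\varpi$ is the restriction of the positive current $\int_X[H_p]\,\frac{\omega^2}{2}(p)$, where $H_p\subset\mathbb P^g$ is the hyperplane of curves through $p$. This current has degree $n$. Its potential $s\mapsto\int_X\log|s|\,\omega^2/2$ is locally bounded on non-zero sections. By [BT], its $g$-th power has total mass $n^g$ and puts no mass on the discriminant. ∎

For a holomorphic top form $\alpha$, let $|\alpha|^2$ be the associated measure, normalised by $|d\log z|^2=\prod d\log|z_i|\,d\arg z_i$. Put $R_t=2\pi\log(1/|t|)$.

**Lemma 5.5.** *Let $V$ be a smooth projective birational model of $M(v)$ over $k$. As $t\to0$ through very general values,*
$$R_t^{-2g}\int_{V_t}|\mathrm{vol}|^2\longrightarrow n^g/g!.$$

*Proof.* We may assume $g\geq1$. Each of the $2n$ triple points contributes a triangle of area $1/2$, so $\int_{Y_t}|\eta|^2=(n+o(1))R_t^2$. It remains to prove
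$$\int_{V_t}|\mathrm{vol}|^2=\frac1{g!}\Big(\int_{Y_t}|\eta|^2\Big)^g.\tag{5.1}$$

All the data are defined over a finitely generated field. For very general $t$, evaluation embeds this field in $\mathbb C$, and the embedding extends to an isomorphism $\Lambda\cong\mathbb C$. So $V_t$ is birational to a moduli space of semistable objects on $Y_t$, for a generic stability condition.

If $g=1$, this is a K3 surface whose second cohomology is Hodge isometric to $v^\perp/v$, which gives (5.1).

If $g>1$, it is birational to a Gieseker moduli space. The birational map is induced by derived equivalences and duality, so it preserves $|\mathrm{vol}|^2$. This is [BM2, Theorem 1.1] for primitive $v$, and [Sa, §1.4] otherwise.

For the Gieseker space, the Mukai homomorphism $v^\perp\to H^2$ is a Hodge isometry, and the Fujiki constant is that of $\mathrm{Hilb}^g(Y_t)$. See [OG, Yo] for primitive $v$, and [PR] in general. The homomorphism sends $[\eta]$ to $\pm[\eta_M]$ [HL, Chapter 10]. So the left side of (5.1) is the same as for $\mathrm{Hilb}^g(Y_t)$, where the identity is immediate. ∎

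### 5.3. Conclusion of argument

We first relate charts to integrals. Let $V$ be a smooth projective $k$-variety of dimension $2g$, with a dense open subset $V^\circ$ and a rational top form $\mathrm{vol}$. A *model* of $V$ is a projective semistable model over a disc with coordinate $t^{1/d}$. Any two models are dominated by a third.

At a zero-dimensional stratum, choose coordinates with $t_0\cdots t_{2g}=t^{1/d}$. Then $(t_1,\dots,t_{2g})$ identifies the $\Lambda$-points specialising to that stratum with $\operatorname{val}^{-1}(\Delta)$, where
$$\Delta=\Big\{w: w_i>0,\ \sum w_i<1/d\Big\}.$$
Let $\mathrm{Sk}$ be the disjoint union of these simplices.

Let $\iota$ be a map from $U_P$ to $V^\circ$ over $\hat k$, defined and étale outside a proper analytic subset. Call $r\in P$ *visible* in the model if it has a neighbourhood $P'$ with the following properties. The map $\iota$ is defined on $U_{P'}$, its image specialises to one zero-dimensional stratum, and
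$$t_i=c_iz^{m_i}(1+\epsilon_i),\qquad\operatorname{val}\epsilon_i>0,\qquad D:=|\det(m_i)|\ne0.$$
Let $Q\subset\mathrm{Sk}$ be the image of $P'$ under $w_i=\operatorname{val}c_i+\langle m_i,r\rangle$. By Hensel's lemma, $\iota$ maps $U_{P'}$ *onto* $\operatorname{val}^{-1}(Q)$, with degree $D$.

An irrational $r$ gives a valuation of rational rank $2g+1$ on $k(V)$. Such a valuation is monomial on some model, and on all models dominating it [MN, §§2.4 and 3.1]. So each irrational point is visible in some model. If an open set is visible in one model, its irrational points are visible in all higher ones.

Write $\mathrm{vol}=h\,d\log t_1\wedge\dots\wedge d\log t_{2g}$. For almost every $w\in\mathrm{Sk}$, the function $h$ has a single dominant monomial. Let $\rho(w)$ be the squared modulus of that monomial if it is a constant, and $0$ otherwise. In $V_t$, change variables to $w_i=\log|t_i|/\log|t|$. Fatou's lemma gives
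$$\int_{\mathrm{Sk}}\rho\le\liminf_{t\to0}R_t^{-2g}\int_{V_t}|\mathrm{vol}|^2.\tag{5.2}$$
If $\iota^*\mathrm{vol}=\gamma\,d\log z$, where $\gamma$ has valuation $0$ and leading coefficient $\gamma_0$, then $\rho=|\gamma_0/D|^2$ on $Q$. Hence
$$\int_Q\rho=|\gamma_0|^2\,\mathrm{Leb}(P')/D.\tag{5.3}$$

*Proof of Theorem 1.3.* For $g=0$, use (S3) and Theorem 1.2. So let $g>0$, and let $U_P\to M$ be the chart of $L$. Apply Lemma 5.2, and let $v_1,\dots,v_l$ be the classes of the distinct factors. Let $V$ be a product of smooth projective models of the $M(v_i)$. Let $V^\circ$ be a dense open subset which embeds in $\prod M(v_i)$. Put
$$\mathbf B=\prod B(v_i),\qquad\mathbf V=\prod n^{g_i}/g_i!.$$
By Lemmas 5.4 and 5.5, $\mathbf B$ has volume $\mathbf V$, and the right side of (5.2) is at most $\mathbf V$.

We must show that every non-empty open subset of $P$ contains an open set on which the theorem holds.

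<u>Step 1:</u> the contribution of $L$. Choose an irrational point in the given open set. Its completed residue field has residue field $\mathbb C$, so every finite extension is generated by roots of monomials. After shrinking $P$ and precomposing with $z\mapsto z^e$, the chart therefore lifts to $T$.

This gives a map $\iota$ to $V^\circ$. By Lemmas 5.1 and 5.2, $\iota^*\mathrm{vol}=\gamma\,d\log z$ with $\operatorname{val}\gamma=0$. Shrink to a box $P'$ which is visible in some model, with degree $D$, and put
$$\varepsilon=|\gamma_0|^2\,\mathrm{Leb}(P')/D>0.$$
In every higher model, almost all of $P'$ is visible. By (5.3), its image in $\mathrm{Sk}$ has $\rho$-measure at least $\varepsilon$.

<u>Step 2:</u> the contribution of the special Lagrangians. The product charts of $\mathbf B$ also map to $V^\circ$, away from proper analytic subsets. Choose a compact set of irrational points of $\mathbf B$ with measure greater than $\mathbf V-\varepsilon$. By compactness, it is visible in a single model, which we take to dominate that of Step 1.

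These charts are injective, so they have $D=1$. Different points of $\mathbf B$ carry non-isomorphic branes, so they have different images in $\mathrm{Sk}$. By Lemma 5.1, $\rho\ge1$ on these images. The visible part of $\mathbf B$ therefore has image of $\rho$-measure greater than $\mathbf V-\varepsilon$.

<u>Step 3:</u> overlap. By (5.2), the two images meet. Both are open, so a non-empty open set of fluxes $r$ maps into the image of $\mathbf B$.

Fix such an $r$, and let $b\in\mathbf B$ have the same image $w\in\mathrm{Sk}$. The chart at $b$ maps onto $\operatorname{val}^{-1}(w)$. So for every brane on $L_r$, the factors $A_i$ are branes on the special Lagrangians given by $b$. This proves (1).

Part (3) follows from Lemma 5.2, once $T$ is shrunk so that the $A_i$ stay distinct. The factors are semistable of non-increasing phase, so the filtration refines the HN filtration. Hence $\sum\mathrm{Area}(K_j)=m(L_r)$, and (2) follows from Theorem 1.1. ∎

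*Proof of Corollary 1.4.* If some brane on $L$ is stable, then so is the generic point of its component $M$. The filtration of Lemma 5.2 then has one factor, and the proof of Theorem 1.3 gives (2).

Conversely, if (2) holds then $M$ contains the chart of a special Lagrangian. It therefore contains a dense open set of stable objects, by Corollary 5.3. The chart of $L$ is étale over $M$, so $L$ with a general local system is stable. Uniqueness of $K_r$ is Lemma 2.4. ∎
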